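\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\firsttheorem}[2]{\medskip\par\noindent{\bf Theorem #1} {\it #2}\medskip}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\price}{\operatorname{price}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Chain}{\mathrm{Chain}}
\newcommand{\Bundle}{\mathrm{Bundle}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{Networks of Low Resistance Are Hard to Design}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every edge of an undirected graph has a cost and a resistance, and one wants to buy edges, within a budget, so that the effective resistance between two terminals is as small as possible. Chan, Lau, Schild, Wong, and Zhou approximated this problem within a constant factor for unit costs and resistances and left the general case open. We prove that, on graphs with $m$ edges, the ratio $2^{(\log m)^{1/2-\varepsilon}}$ is unattainable unless NP has quasi-polynomial algorithms. For polynomially bounded costs, we attain the ratio $2^{(\log m)^{1/2+o(1)}}$ in quasi-polynomial time.

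We also confirm their conjecture that the convex relaxation of the unit case has integrality gap two. The proofs build on the function with which Bonifaci, Mehlhorn, and Varma analyzed the slime mold Physarum: the cost of a network divided by its minimum cut.
\end{abstract}

\tableofcontents

\section{Introduction}

A current is to be sent between two terminals, and there is not enough money for all the available wires. Which wires should be bought? Chan, Lau, Schild, Wong, and Zhou~\cite{CLSWZ} studied this question under the name \emph{network design for $s$-$t$ effective resistance}.

The input is a connected undirected multigraph $G=(N,E)$ with $m\ge 4$ edges, terminals $s_0$ and $s_1$, a cost $c_e>0$ and a resistance $r_e>0$ for each edge, and a budget $k$. For $H\subseteq E$, let $c(H)=\sum_{e\in H}c_e$. The effective resistance of $H$ is given by Thomson's principle,
\begin{equation}\label{eq:thomson}
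R(H)=\min\Big\{\sum_{e\in H} r_ef_e^2 \;:\; f \text{ is an $s_0$-$s_1$ flow of value one in } H\Big\}.
\end{equation}
The \emph{design problem} is to minimize $R(H)$ subject to $c(H)\le k$, and $\OPT$ denotes its optimum. We assume that the budget suffices for some $s_0$-$s_1$ path. Logarithms are binary.

Chan et al.\ gave a constant-factor approximation for unit costs and resistances. For weighted instances, they excluded ratios below two, assuming the small-set expansion conjecture. The approximability of the general problem remained open, and we know of no later result that excludes a constant ratio.

Our main result consists of a lower bound and an upper bound that agree in the exponent. We write QP for deterministic time $2^{(\log n)^{O(1)}}$.

\firsttheorem{[Theorem~\ref{thm:hard} in Section~\ref{sec:hard}]}{Unless $\mathrm{P}=\mathrm{NP}$, the design problem has no polynomial-time constant-factor approximation. Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no quasi-polynomial algorithm has ratio $2^{(\log m)^{1/2-\varepsilon}}$, for any fixed $\varepsilon>0$. This remains true if the budget may be exceeded by the same factor.}

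\firsttheorem{[Theorem~\ref{thm:alg} in Section~\ref{sec:alg}]}{For integer data and any integer $1\le h\le\log m$, the design problem can be approximated within $m^{3/h}(\log m)^{O(h)}\log^2(2k)$, without exceeding the budget, in time $m^{O(h)}$ times a polynomial in the input length.}

If $k$ is polynomial in $m$, as it is in our hard instances, this gives the ratio $m^{\varepsilon}$ in polynomial time and the ratio $2^{O(\sqrt{\log m\log\log m})}$ in quasi-polynomial time. Unless $\mathrm{NP}\subseteq\mathrm{QP}$, the exponent $1/2$ is therefore exact.

The proofs start from the analysis of Physarum by Bonifaci, Mehlhorn, and Varma~\cite{BMV}. There, an edge is a tube of \emph{length} $L_e$ and \emph{diameter} $D_e$, with cost $L_eD_e$ and resistance $L_e/D_e$. Every instance has this form: put $L_e=\sqrt{c_er_e}$ and $D_e=\sqrt{c_e/r_e}$. Let $C(H)$ be the minimum $s_0$-$s_1$ cut of $H$ under the capacities $D_e$. The main term of their Lyapunov function is the normalized cost
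\begin{equation}\label{eq:V}
V(H)=\frac{1}{C(H)}\sum_{e\in H}L_eD_e .
\end{equation}
They connect it with the electrical flow by inserting a scaled maximum flow into \eqref{eq:thomson}. They also show that minimizing it over freely chosen diameters is a shortest path problem.

In the design problem, a tube is either bought at its given diameter or left out. We prove that $V$ is then hard to minimize. The function suits an induction, because it does not change when all diameters are scaled. We substitute a network into itself $h$ times, guided by a label cover instance. Each substitution adds five to the least value of $V$ if the instance is satisfiable. Otherwise it doubles our lower bound on $V$, because most of the flow must cross three inner copies instead of one. The maximum-flow test carries this gap over to resistances.

The algorithm also works with minimum cuts. It builds capacity vectors by series and parallel composition, and the same test converts their cuts into bounds on resistance. Its analysis shows that every flow can be imitated by such a composition of depth $h$.

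The hardness needs tubes of very different diameters. For equal diameters, which include the unit case, we prove the conjecture of~\cite{CLSWZ} on the natural convex relaxation.

\firsttheorem{[Theorem~\ref{thm:two} in Section~\ref{sec:equal}]}{For equal diameters and arbitrary lengths, the integrality gap of the convex relaxation is exactly two.}

Finally, our construction shows that a classical design problem stays hard when its demand is relaxed.

\firsttheorem{[Theorem~\ref{thm:cap} in Section~\ref{sec:cap}]}{Let $\gamma=2^{(\log m)^{1/2-\varepsilon}}$. Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no quasi-polynomial algorithm for undirected single-pair capacitated network design meets a $1/\gamma$ fraction of the demand at $\gamma$ times the optimal cost.}

Section~\ref{sec:related} reviews earlier work, and Section~\ref{sec:discussion} lists the questions that remain. The proofs begin in Section~\ref{sec:equal} with the simple case of equal diameters. Section~\ref{sec:facts} collects facts on resistances and cuts. The lower bound is proved in Section~\ref{sec:hard} and the upper bound in Section~\ref{sec:alg}. Section~\ref{sec:cap} treats capacitated design.

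\section{Related Work}\label{sec:related}

For unit costs and resistances, Chan et al.~\cite{CLSWZ} proved NP-hardness and rounded the convex relaxation by sampling flow paths. Their ratio is eight, or less than five with a finer analysis, and it approaches two when the budget is much larger than the distance between the terminals. They also gave an approximation scheme for series-parallel graphs. Lau and Zhou~\cite{LZ} handle resistance constraints by spectral rounding, with an additive error in the cost that is proportional to the number of vertices times the largest edge cost.

Single-pair capacitated design is as hard as label cover in directed graphs~\cite{EKS,CCKK}. Chakrabarty, Krishnaswamy, Li, and Narayanan~\cite{CKLN} extended this to undirected graphs, for algorithms that meet the demand in full. Such a result does not bound approximate resistance, which tolerates the loss of part of the flow. Andrews, Antonakopoulos, and Zhang~\cite{AAZ} obtained polylogarithmic ratios for routing with a fixed cost plus a convex cost on each edge. They assume that the cost functions of the edges are proportional, which in our terms means equal diameters.

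We borrow several techniques. Letting an edge purchase select a label is the standard gadget of the directed reductions. Amplifying a gap by self-composition goes back at least to~\cite{KMR,HK}. Trading recursion depth against approximation ratio is familiar from directed Steiner trees~\cite{CCC}, and greedy choice by marginal quadratic cost is familiar from load balancing~\cite{AAG}. Aggregating small flows with the help of connectivity arguments appears in~\cite{AAZ}.

\section{Discussion and Open Problems}\label{sec:discussion}

When diameters can vary continuously, the local rule of Physarum minimizes $V$. When they are prescribed, no efficient algorithm comes close, under the assumptions above. This holds even if all tubes have the same length.

Our two bounds meet only in quasi-polynomial time. Can a ratio $m^{o(1)}$ be reached in polynomial time? Can the factor $\log^2(2k)$ be removed for exponentially large costs? For equal diameters, a ratio below two cannot be proved against the convex relaxation, and we do not determine the best ratio. Our algorithm does not address several pairs of terminals.

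\section{Equal Diameters}\label{sec:equal}

After scaling, equal diameters mean $c_e=r_e=L_e$. The relaxation of~\cite{CLSWZ} allows a fraction $x_e\in[0,1]$ of each edge to be bought. Its value is
\[
R^*=\min\Big\{\sum_e L_e f_e^2/x_e \;:\; f\text{ a flow of value one},\ x\in[0,1]^E,\ \sum_eL_ex_e\le k\Big\},
\]
where $0/0=0$ and $t/0=\infty$ for $t>0$. The optimality conditions below are essentially those of~\cite{CLSWZ}. On partially bought edges they say that the potential drop equals the length, as in an equilibrium of Physarum.

\begin{lemma}\label{lem:kkt}
Either some $H$ with $c(H)\le k$ has $R(H)\le R^*$, or there are an orientation of the edges, a flow $f\ge0$ of value $F\ge1$, and potentials $p$ such that
\begin{enumerate}
\item[(i)] $p_u-p_v=L_e\max(1,f_e)$ for every edge $e=(u,v)$ with $f_e>0$;
\item[(ii)] $\sum_eL_e\min(1,f_e)=k$;
\item[(iii)] $R^*=\Delta/F$, where $\Delta=p_{s_0}-p_{s_1}$.
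\end{enumerate}
\end{lemma}
\begin{proof}
The program is convex and its budget constraint can be satisfied strictly. So there is a multiplier $\alpha\ge0$ such that an optimal pair $(f,x)$ minimizes $\sum_eL_e(f_e^2/x_e+\alpha x_e)$ without that constraint. If $\alpha=0$, then $x_e=1$ on the support of $f$, and we take $H=\supp f$.

Let $\alpha>0$, so that the budget constraint is tight. Multiply $f$ by $F=\alpha^{-1/2}$ and orient the edges along $f$. Minimizing over $x$ gives $x_e=\min(1,f_e)$, which proves (ii). It also shows that $f$ minimizes $\sum_eL_e\psi(f_e)$ among flows of value $F$, where $\psi(t)=|t|$ for $|t|\le1$ and $\psi(t)=(1+t^2)/2$ otherwise. Since $\psi'(t)=\max(1,t)$ for $t>0$, the multipliers of flow conservation give (i). Hence
\[ F^2R^*=\sum_eL_ef_e\max(1,f_e)=\sum_{e=(u,v)}f_e(p_u-p_v)=F\Delta .\]

By (i), $f$ is acyclic. If $F<1$, then $f_e<1$ for all $e$. Comparison with the flow along a shortest path, of length $d\le k$, then gives $k=\sum_eL_e\psi(f_e)\le Fd<k$, which is impossible.
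\end{proof}

\begin{theorem}\label{thm:two}
For equal diameters, some $H$ satisfies $c(H)\le k$ and $R(H)\le2R^*$. It is obtained from an optimal fractional solution by one minimum cost flow computation. The factor two is best possible, even for unit lengths.
\end{theorem}
\begin{proof}
Take $f$ from Lemma~\ref{lem:kkt}, and let $j=\lfloor F\rfloor$ and $\lambda=j/F\in(1/2,1]$. Among the flows $g$ of value $j$ with $0\le g_e\le\lceil\lambda f_e\rceil$, minimize $\sum_{e:f_e<1}L_eg_e$. The flow $\lambda f$ is feasible, and there is an integral optimum $g$. Its support $H$ satisfies
\[ c(H)\le\sum_{e:f_e\ge1}L_e+\lambda\sum_{e:f_e<1}L_ef_e\le k .\]
As $\lceil t\rceil\le2t$ for $t\ge1/2$, we have $g_e\le2\lambda\max(1,f_e)$. Also $g_e=0$ whenever $f_e=0$. So (i) gives
\[ \sum_eL_eg_e^2\le2\lambda\sum_{e=(u,v)}g_e(p_u-p_v)=2\lambda j\Delta .\]
Inserting $g/j$ into \eqref{eq:thomson} yields $R(H)\le2\lambda\Delta/j=2R^*$.

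For the lower bound, known from~\cite{CLSWZ}, take two disjoint paths of $d$ unit edges and $k=2d-1$. Then $\OPT=d$, while uniform $x$ gives $R^*\le d^2/(2d-1)$.
\end{proof}

\section{Resistances, Cuts, and Simple Facts}\label{sec:facts}

We write $R_{ab}(H)$ for the effective resistance between arbitrary vertices $a$ and $b$. It does not increase when edges are added, and it satisfies the triangle inequality~\cite{KR}. A \emph{load} is a vector $g\in\mathbb{R}_{\ge0}^E$, and $C_{ab}(g)$ is the minimum $a$-$b$ cut under the capacities $g_e$. The coordinatewise maximum of two loads is $g\vee g'$. Part (i) of the next lemma is the maximum-flow test of~\cite{BMV}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] If $C_{ab}(g)\ge\Phi>0$, then $R_{ab}(\supp g)\le\sum_er_eg_e^2/\Phi^2$.
\item[(ii)] $C_{ab}(g+g')\ge C_{ab}(g)+C_{ab}(g')$ and $C_{ab}(g\vee g')\ge\min\{C_{av}(g),C_{vb}(g')\}$.
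\item[(iii)] If all lengths are one and $C(H)>0$, then $V(H)\le c(H)R(H)\le V(H)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By the max-flow min-cut theorem, there is a flow $f$ of value $\Phi$ with $|f_e|\le g_e$. Use $f/\Phi$ in Thomson's principle.

(ii) The first claim holds cut by cut. A cut that separates $a$ from $b$ separates $a$ from $v$ or $v$ from $b$, which gives the second.

(iii) Part (i), with $g_e=D_e$ on $H$, gives $R(H)\le c(H)/C(H)^2$. Conversely, let $f$ attain \eqref{eq:thomson}. Summing over a minimum cut and using Cauchy--Schwarz,
\[ 1\le\Big(\sum|f_e|\Big)^2\le\Big(\sum f_e^2/D_e\Big)\Big(\sum D_e\Big)\le R(H)\,C(H). \qedhere\]
\end{proof}

The algorithm's analysis uses two classical theorems on undirected multigraphs with at most $n$ vertices, where $n\ge2$.

\smallskip\noindent\textbf{Karger's Sampling Theorem~\cite{Karger}.} There is a constant $\kappa\ge2$ with the following property. Let $J$ be $B$-edge-connected, and keep each edge independently with probability $\pi=\min(1,\kappa\log n/B)$. With positive probability, every cut keeps a fraction between $\pi/2$ and $3\pi/2$ of its edges.

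\smallskip\noindent\textbf{The Flow-Cut Theorem~\cite{LLR,AR}.} Let demands between pairs of vertices be given, such that the demand separated by any cut is at most $\lambda$ times its number of edges. Then all demands can be routed simultaneously and fractionally with total flow $O(\lambda\log n)$ on each edge.

\begin{lemma}\label{lem:thin}
There is a number $\rho=O(\log^2m)$, $\rho\ge1$, with the following property. For $B\ge2$, every $B$-edge-connected multigraph $J$ on at most $m+1$ vertices has a set $Y$ of edges such that
\begin{enumerate}
\item[(i)] $Y$ contains at least a $1/B$ fraction of every cut of $J$;
\item[(ii)] one can simultaneously route $B$ units of flow between the ends of each edge of $Y$, with total flow at most $\rho$ on each edge of $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be Karger's sample for $n=m+1$. Since $\pi/2\ge1/B$, (i) holds. The demands in (ii) satisfy the hypothesis of the flow-cut theorem with $\lambda=3\pi B/2=O(\log m)$.
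\end{proof}

\section{Hardness}\label{sec:hard}

In this section all lengths are one. An edge of diameter $D$ thus has cost $D$, capacity $D$, and resistance $1/D$.

\subsection{The Networks}

A \emph{label cover} instance has two disjoint sets $U_0,U_1$ of variables, an alphabet $\Sigma$, and $q$ constraints. A constraint joins some $u\in U_0$ to some $v\in U_1$ and has a nonempty set of allowed pairs in $\Sigma\times\Sigma$. The instance is \emph{regular} if every variable of $U_j$ occurs in $q/|U_j|$ constraints, for $j=0,1$.

We use the following consequence of the PCP theorem and parallel repetition~\cite{ALMSS,Raz,Feige}. Given a 3SAT formula of size $\nu$ and an integer $t\ge1$, one can construct a regular instance in time $\nu^{O(t)}$. If the formula is satisfiable, some labeling satisfies all constraints. Otherwise, every labeling satisfies at most $2^{-t}q$ of them.

Fix $h\ge1$ and take $t=9h+10$. Put $w_v=1/|U_j|$ for $v\in U_j$. We define networks $G_0,\dots,G_h$. The network $G_0$ is one edge of diameter one. For $i\ge1$, the network $G_i$ has vertices $s_0$, $s_0'$, $s_1$, a vertex $v$ for each variable, and a vertex $(v,\sigma)$ for each variable and label. It consists of
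\begin{itemize}
\item[-] the \emph{gate} $s_0s_0'$, of diameter one;
\item[-] for each variable $v$, a \emph{variable edge} of diameter $w_v$, which joins $v$ to $s_0'$ if $v\in U_0$ and to $s_1$ if $v\in U_1$;
\item[-] for each $v$ and $\sigma$, a \emph{label edge} of diameter $w_v$ between $v$ and $(v,\sigma)$;
\item[-] for each constraint on $u,v$ and each of its allowed pairs $(\sigma,\tau)$, a \emph{copy} of $G_{i-1}$ with all diameters divided by $q$, whose terminals are identified with $(u,\sigma)$ and $(v,\tau)$.
\end{itemize}
Every $G_i$ has an $s_0$-$s_1$ cut of capacity one. The network $G_h$ has $m$ edges, where $q^h\le m\le\nu^{O(h^2)}$. Each of its diameters is $1/d$ for a divisor $d$ of $q^h$. It contains an $s_0$-$s_1$ path of $5h+1$ edges, which costs at most $5h+1$.

\subsection{The Normalized Cost}

\begin{lemma}\label{lem:yes}
If the formula is satisfiable, $G_i$ contains a set $H_i$ with $C(H_i)=1$ and $c(H_i)=5i+1$.
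\end{lemma}
\begin{proof}
This is clear for $i=0$. For $i\ge1$, fix a satisfying labeling. Take the gate, all variable edges, and the label edges of the chosen labels. These cost five in total. For each constraint, add $H_{i-1}$ inside the copy that belongs to the chosen pair. These sets cost $c(H_{i-1})$ in total. Sending $1/q$ through each of them gives a flow of value one, which is feasible by regularity.
\end{proof}

\begin{lemma}\label{lem:no}
If the formula is unsatisfiable and $0\le i\le h$, every set $H$ of edges of $G_i$ satisfies $c(H)\ge2^iC(H)$.
\end{lemma}
\begin{proof}
The case $i=0$ is clear. Let $i\ge1$, write $C=C(H)$ and $K=2^h$, and suppose that $c(H)<2^iC$. Then $C>0$, so $H$ contains the gate. Since $C\le1$, we get
\begin{equation}\label{eq:range}
c(H)<K\qquad\text{and}\qquad C>c(H)/K\ge1/K .
\end{equation}

For a copy $j$, let $C_j\le1/q$ be the minimum cut between its terminals, counting only its edges in $H$. By induction and scaling, these edges cost at least $2^{i-1}C_j$. Replace each copy by a single edge of capacity $C_j$. This does not change the maximum flow value. Decompose an acyclic maximum flow into paths.

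Without the replaced copies, the graph consists of two trees, one containing $s_0$ and one containing $s_1$, and every copy joins the two. So each path crosses an odd number of copies. Call a path \emph{direct} if it crosses only one, and let $C'$ be the flow on direct paths. Then
\[ 2^iC>c(H)\ge2^{i-1}\sum_jC_j\ge2^{i-1}\big(C'+3(C-C')\big). \]
Therefore $C'>C/2>1/(2K)$.

We turn the direct paths into a labeling. Let $\Lambda_v$ be the set of labels of $v$ whose label edges are in $H$. A direct path has the form
\[ s_0,\ s_0',\ u,\ (u,\sigma),\ (v,\tau),\ v,\ s_1, \]
where $\sigma\in\Lambda_u$, $\tau\in\Lambda_v$, and $(\sigma,\tau)$ is allowed by the constraint whose copy it crosses. Call $v$ \emph{crowded} if $|\Lambda_v|>M=4K^2$. By \eqref{eq:range}, $\sum_vw_v|\Lambda_v|<K$, so the variable edges of crowded variables have total capacity less than $1/(4K)$. Hence the direct paths that avoid crowded variables carry more than $1/(4K)$.

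The copies of a single constraint carry at most $M^2/q$ of this flow. Thus more than $q/(4KM^2)$ constraints have two uncrowded variables $u,v$ and an allowed pair in $\Lambda_u\times\Lambda_v$. Give each variable with nonempty $\Lambda_v$ an independent uniform label from $\Lambda_v$. The expected number of satisfied constraints exceeds $q/(4KM^4)=2^{-9h-10}q$. This contradicts the choice of $t$.
\end{proof}

\begin{theorem}\label{thm:hard}
Call an algorithm a $\gamma$-approximation in the weak sense if it returns $H$ with $c(H)\le\gamma k$ and $R(H)\le\gamma\,\OPT$.
\begin{enumerate}
\item[(i)] Unless $\mathrm{P}=\mathrm{NP}$, no polynomial algorithm achieves this for a constant $\gamma$.
\item[(ii)] Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no quasi-polynomial algorithm achieves this for $\gamma=2^{(\log m)^{1/2-\varepsilon}}$, where $\varepsilon>0$ is fixed.
\end{enumerate}
Both statements hold for polynomially bounded integer data, and under any one of the following restrictions: equal lengths, equal costs, equal resistances.
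\end{theorem}
\begin{proof}
Run the algorithm on $G_h$ with $k=5h+1$. If the formula is satisfiable, Lemmas~\ref{lem:yes} and~\ref{lem:basic}(iii) give $\OPT\le5h+1$. The output then has $c(H)R(H)\le\gamma^2(5h+1)^2$. If the formula is unsatisfiable, Lemmas~\ref{lem:no} and~\ref{lem:basic}(iii) give $c(H)R(H)\ge2^h$ for every $H$ that connects the terminals. So the algorithm decides satisfiability whenever
\begin{equation}\label{eq:gap}
\gamma^2(5h+1)^2<2^h .
\end{equation}

For (i), choose a large constant $h$. Then $m$ is polynomial in $\nu$. For (ii), choose $h=\lceil(\log\nu)^{1/\varepsilon}\rceil$. Then $m$ is quasi-polynomial in $\nu$, and $\log m=O(h^{2+\varepsilon})$. Hence $\log\gamma=o(h)$, and \eqref{eq:gap} holds for large $\nu$.

The lengths in $G_h$ are equal. To make the resistances equal instead, replace an edge of diameter $1/d$ by a path of $d$ edges, each of resistance one and cost $1/d^2$. To make the costs equal, use a path of $q^h/d$ edges, each of cost $q^{-h}$ and resistance $d^2/q^h$. An incomplete path carries no flow, so the problem is unchanged, and it has at most $m^2$ edges. In all three cases, multiplying costs, budget, and resistances by $q^{2h}\le m^2$ makes them polynomially bounded integers.
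\end{proof}

\section{Approximation}\label{sec:alg}

Costs, resistances, and the budget are now positive integers. Fix an integer $1\le h\le\log m$ and let $B=\lceil(2m)^{1/h}\rceil\ge2$.

\subsection{Chains and Bundles}

For a parameter $\mu>0$, put $\langle y,z\rangle=\mu\sum_er_ey_ez_e$ and $\|y\|^2=\langle y,y\rangle$. The \emph{price} of a load $g$ against a \emph{background} load $y$ is
\[ \price(g\mid y)=c(\supp g)+\|y+g\|^2-\|y\|^2 .\]
It is a sum over the edges of nondecreasing functions of $g_e$ that vanish at zero. It is at least $\|g\|^2$, and
\begin{align}
\price(g\vee g'\mid y)&\le\price(g\mid y)+\price(g'\mid y),\label{eq:series}\\
\price(g+g'\mid y)&\le\price(g\mid y)+\price(g'\mid y+g).\label{eq:parallel}
\end{align}

Two procedures call each other. Both take distinct vertices $a,b$ and a background $y$, and return a load.

\smallskip\noindent$\Chain_i(a,b,y)$, for $i\ge0$. The \emph{links of level $i$} are the edges $e$ of $G$, with the load $B^i\mathbf{1}_e$, and, if $i\ge1$, the pairs $\{u,v\}$ of vertices, with the load $\Bundle_i(u,v,y)$. Links of the second kind are called \emph{bundles}. Price each link against $y$, find a cheapest $a$-$b$ path of links, and return the coordinatewise maximum of their loads.

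\smallskip\noindent$\Bundle_i(a,b,y)$, for $i\ge1$. For $j=1,\dots,B$, compute
\[ g^j=\Chain_{i-1}(a,b,\,y+g^1+\dots+g^{j-1}), \]
and return $g^1+\dots+g^B$.

\smallskip
By Lemma~\ref{lem:basic}(ii) and induction, both procedures return a load $g$ with $C_{ab}(g)\ge B^i$. A call of level $i\le h$ leads to $m^{O(h)}$ further calls.

The algorithm compiles a \emph{catalogue}. It contains each edge $e$, with cost $c_e$ and resistance $r_e$. It also contains the support $H$ of $\Bundle_i(u,v,0)$, as an item that joins $u$ to $v$ with cost $c(H)$ and resistance $R_{uv}(H)$. Such an item is included for all pairs $\{u,v\}$, all $1\le i\le h$, and all powers of two $\mu$ between $1/(8m^2\sum_er_e)$ and $k$.

A \emph{route} is a walk of items. Its cost and resistance are the sums over its items. The algorithm finds an $s_0$-$s_1$ route of cost at most $k$ whose resistance is at most twice the least possible for such routes. This is a restricted shortest path problem, for which the guarantee is available in polynomial time~\cite{Hassin,LR}.

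The output is the union of the items on the route. It costs at most $k$. By the triangle inequality, its effective resistance is at most the resistance of the route. It remains to prove that a good route exists.

\subsection{Imitating a Flow}

Call a flow $f\ge0$ between distinct vertices $a$ and $b$ \emph{admissible} if it is integral and acyclic, has value $1\le F\le2m$, and satisfies $c(f):=c(\supp f)\le k$. Here edges are oriented along $f$. Let $\Gamma=10\rho$, with $\rho$ from Lemma~\ref{lem:thin}.

\begin{lemma}\label{lem:structure}
Fix $\mu$ and an admissible flow $f$, and let $\Theta=Bc(f)+\|f\|^2$. For every $i\ge0$ with $B^i\le F$, there is a multigraph $M_i$ whose edges, called \emph{units}, are copies of links of level $i$, such that:
\begin{enumerate}
\item[(a)] $M_i$ contains $\lceil F/B^i\rceil$ edge-disjoint $a$-$b$ paths.
\item[(b)] An edge $e$ of $G$ has at most $\lceil f_e/B^i\rceil$ copies in $M_i$, and none unless $f_e\ge B^i/2$.
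\item[(c)] Each unit $x$ that is a bundle has a number $p_x\ge0$ and a load $z_x$ such that its price against any background $y$ is at most $p_x+\langle y,z_x\rangle$. Summed over these units, $\sum z_x\le\Gamma^if$ and $\sum p_x\le\Gamma^{2i}\Theta$.
\end{enumerate}
\end{lemma}

We will use that, by (b), the number of copies of $e$ is at most
\begin{equation}\label{eq:copies}
2f_e/B^i\le4f_e^2/B^{2i}\qquad\text{if there is any copy.}
\end{equation}

\begin{proof}
Let $M_0$ have $f_e$ copies of each edge $e$. Suppose that $M_i$ is given and $B^{i+1}\le F$. Fix $\lceil F/B^i\rceil\ge B$ edge-disjoint simple $a$-$b$ paths in $M_i$.

\emph{Construction.} Call a vertex a \emph{junction} if it lies on at least $B$ of the paths. Both $a$ and $b$ are junctions. Cut the paths at all junctions, and let $J$ be the multigraph on the junctions with one edge for each resulting segment. Every other junction is joined to $a$ by $B$ edge-disjoint paths of $J$, so $J$ is $B$-edge-connected.

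Let $m_e$ be the number of copies of an edge $e$ of $G$ that the paths use. Call $e$ \emph{heavy} if $m_e\ge B$. The ends of a heavy edge are junctions, so each of its used copies is a segment. Obtain $J'$ from $J$ by keeping only $B$ copies of each heavy edge. Then $J'$ is still $B$-edge-connected.

Apply Lemma~\ref{lem:thin} to $J'$ to get $Y$. Let $M_{i+1}$ consist of $\lceil m_e/B\rceil$ copies of each heavy edge $e$, and of one bundle between the ends of each member of $Y$.

\emph{Properties (a) and (b).} In any cut of the junctions, $M_{i+1}$ has at least $1/B$ times as many edges as $J$. An $a$-$b$ cut of $J$ has at least $F/B^i$ edges, so Menger's theorem gives (a). For a heavy edge, $\lceil m_e/B\rceil\le\lceil f_e/B^{i+1}\rceil$, and $B\le m_e\le2f_e/B^i$ by \eqref{eq:copies}. This gives (b).

\emph{Property (c).} A unit $\xi$ of $M_i$ that is a copy of an edge $e$ also has price $p_\xi+\langle y,z_\xi\rangle$, with $p_\xi=c_e+\mu r_eB^{2i}$ and $z_\xi=2B^i\mathbf{1}_e$. Let $S$ be the set of units that lie on the segments of $J'$. It has at most $B$ copies of each edge. By \eqref{eq:copies}, the copies of $e$ in $S$ contribute at most $Bc_e+4\mu r_ef_e^2$ to the sum of the $p_\xi$, and at most $4f_e\mathbf{1}_e$ to the sum of the $z_\xi$. Together with (c) for $M_i$, this gives
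\begin{equation}\label{eq:totals}
\sum_{\xi\in S}z_\xi\le5\Gamma^if,\qquad\sum_{\xi\in S}p_\xi\le5\Gamma^{2i}\Theta .
\end{equation}

Let $x\in Y$ have ends $u,v$. The flow of value $B$ from Lemma~\ref{lem:thin} is a weighted family of $u$-$v$ walks of units. Let $\theta_x(\xi)$ be the amount that passes through $\xi\in S$, so that $\sum_x\theta_x(\xi)\le\rho$. Put
\[ \bar p_x=\sum_\xi\theta_x(\xi)p_\xi,\qquad\bar z_x=\sum_\xi\theta_x(\xi)z_\xi .\]
A cheapest path of links costs no more than the average walk in this family. By \eqref{eq:series}, the price of $\Chain_i(u,v,y')$ against $y'$ is therefore at most $(\bar p_x+\langle y',\bar z_x\rangle)/B$, for every $y'$.

Now let $g=\Bundle_{i+1}(u,v,y)$ and $P=\price(g\mid y)$. Each of the $B$ chains in $g$ has a background $y'\le y+g$. By \eqref{eq:parallel} and Cauchy--Schwarz,
\[ P\le\bar p_x+\langle y+g,\bar z_x\rangle\le\bar p_x+\langle y,\bar z_x\rangle+\tfrac12\|g\|^2+\tfrac12\|\bar z_x\|^2 .\]
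Since $\|g\|^2\le P$, we may take $p_x=2\bar p_x+\|\bar z_x\|^2$ and $z_x=2\bar z_x$.

By \eqref{eq:totals}, $\sum_x\bar z_x\le\frac12\Gamma^{i+1}f$ and $\sum_x\bar p_x\le\frac12\Gamma^{2i+1}\Theta$. The first bound gives the claim on $\sum z_x$. As loads are nonnegative, $\sum_x\|\bar z_x\|^2\le\|\sum_x\bar z_x\|^2$. Hence
\[ \sum_xp_x\le\Gamma^{2i+1}\Theta+\tfrac14\Gamma^{2i+2}\|f\|^2\le\Gamma^{2i+2}\Theta.\qedhere\]
\end{proof}

\subsection{Keeping the Budget}

Lemma~\ref{lem:structure} overspends by a large factor. We recover this factor by using only one of its paths. Put
\[ \ell=\lfloor\log k\rfloor+1,\qquad\eta=\frac1{4\ell},\qquad T=B\Gamma^{2h},\qquad A=\frac{384\,BT^2}{\eta^2}. \]
For an admissible flow, let $\cR(f)=\sum_er_ef_e^2/F^2$. Call $f$ \emph{spread} if
\[ \sum_ec_ef_e/F\le(1-\eta/2)\,c(f). \]

\begin{lemma}\label{lem:spread}
If an admissible $a$-$b$ flow $f$ is spread, there is an $a$-$b$ route of cost at most $c(f)$ and resistance at most $A\,\cR(f)$.
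\end{lemma}
\begin{proof}
Choose the power of two $\mu$ with $c(f)/2<\|f\|^2\le c(f)$. It lies in the range of the catalogue, because $1\le c(f)\le k$ and $1\le\sum_er_ef_e^2\le4m^2\sum_er_e$. Let $\Phi=B^i$ be the largest power of $B$ that does not exceed $\max\{1,\eta F/(12T)\}$. Then $\Phi\le F$, $i\le h$, and $F/\Phi\le12BT/\eta$.

Pick one of the paths in Lemma~\ref{lem:structure}(a) uniformly at random, and regard it as a route. Each path has probability at most $\Phi/F$. The bundles of $M_i$ have total price at most $2Tc(f)$ against the background zero. So the expected cost is at most
\[ \frac\Phi F\Big(\sum_ec_e\lceil f_e/\Phi\rceil+2Tc(f)\Big)\le\sum_e\frac{c_ef_e}F+\frac{3T\Phi}F\,c(f). \]
If $i\ge1$, the last term is at most $\eta c(f)/4$. If $i=0$, it can be dropped, since there is no rounding and there are no bundles. In both cases the expected cost is at most $(1-\eta/4)c(f)$.

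By Lemma~\ref{lem:basic}(i), the resistance of a bundle is at most its price divided by $\mu\Phi^2$. The bundles of $M_i$ therefore have total resistance at most $4T\sum_er_ef_e^2/\Phi^2$. By \eqref{eq:copies}, the other units have total resistance at most $4\sum_er_ef_e^2/\Phi^2$. The expected resistance is thus at most
\[ 8T\,\frac F\Phi\,\cR(f)\le\frac{96BT^2}{\eta}\,\cR(f). \]
By Markov's inequality, the cost is at most $c(f)$ with probability at least $\eta/4$. Conditioned on this event, the expected resistance is at most $A\,\cR(f)$.
\end{proof}

\begin{lemma}\label{lem:route}
Let $f$ be an admissible $a$-$b$ flow with $c(f)<2^j$, for an integer $j\ge0$. There is an $a$-$b$ route of cost at most $c(f)$ and resistance at most $A(1-2\eta)^{-2j}\cR(f)$.
\end{lemma}
\begin{proof}
We use induction on $j$. The case $j=0$ is vacuous, and spread flows are covered by Lemma~\ref{lem:spread}. So assume that $\sum_ec_e(1-f_e/F)<\eta c(f)/2$, where the sum is over $\supp f$. Call $e$ \emph{dominant} if $f_e>(1-\eta)F$. The other edges of $\supp f$ cost less than $c(f)/2$ in total.

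Decompose $f$ into $F$ unit paths, and fix a topological order of its support. Any two dominant edges lie on more than $(1-2\eta)F$ common paths. So the dominant edges can be listed as $(u_1,v_1),\dots,(u_t,v_t)$, where $v_i$ comes no later than $u_{i+1}$. Put $v_0=a$ and $u_{t+1}=b$.

For $0\le i\le t$ with $v_i\ne u_{i+1}$, more than $(1-2\eta)F$ of the unit paths visit both vertices. Let $f^i$ be the sum of their portions from $v_i$ to $u_{i+1}$. Then $f^i\le f$ is admissible. By the topological order, the supports of the $f^i$ are disjoint and contain no dominant edge. Hence $c(f^i)<2^{j-1}$, and
\[ \sum_ic(f^i)+\sum_{e\text{ dominant}}c_e\le c(f),\qquad\sum_i\cR(f^i)+\sum_{e\text{ dominant}}r_e\le\frac{\cR(f)}{(1-2\eta)^2}. \]
Concatenate the dominant edges with the routes that the induction hypothesis gives for the $f^i$.
\end{proof}

\begin{theorem}\label{thm:alg}
The algorithm is deterministic and runs in time $m^{O(h)}$ times a polynomial in the input length. It returns $H$ with $c(H)\le k$ and
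\[ R(H)\le m^{3/h}(\log m)^{O(h)}\log^2(2k)\cdot\OPT . \]
\end{theorem}
\begin{proof}
The catalogue uses polynomially many values of $\mu$, which gives the running time.

Let $Q$ be the electrical flow of value one in an optimal solution. It is acyclic, and it decomposes into at most $m$ paths. Multiply the path values by $2m$ and round them down. The result is an admissible flow $f\le2m|Q|$ of value $F\ge m$, so $\cR(f)\le4\,\OPT$.

Apply Lemma~\ref{lem:route} with $j=\ell$. Since $(1-2\eta)^{-2\ell}\le4$, some route of cost at most $k$ has resistance at most $16A\cdot\OPT$. The algorithm loses a further factor of two. Finally, $A=O(B^3\Gamma^{4h}\ell^2)$, where $B\le4m^{1/h}$ and $\Gamma=O(\log^2m)$.
\end{proof}

The choice $h=\lceil\sqrt{\log m/\log\log m}\,\rceil$ gives the ratio $2^{O(\sqrt{\log m\log\log m})}\log^2(2k)$ in quasi-polynomial time.

\section{The Capacitated Design Problem}\label{sec:cap}

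In single-pair capacitated network design, the edges of an undirected graph have costs and capacities. One seeks a cheapest subgraph whose minimum $s_0$-$s_1$ cut reaches a given demand. Lemmas~\ref{lem:yes} and~\ref{lem:no} concern cuts, so they apply to this problem directly.

\begin{theorem}\label{thm:cap}
Fix $\varepsilon>0$ and let $\gamma=2^{(\log m)^{1/2-\varepsilon}}$. Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no quasi-polynomial algorithm always finds a subgraph that meets a $1/\gamma$ fraction of the demand and costs at most $\gamma$ times the optimum for the full demand. This holds even if the cost of every edge equals its capacity.
\end{theorem}
\begin{proof}
Use $G_h$ with demand one, and choose $h$ as in the proof of Theorem~\ref{thm:hard}(ii). If the whole network does not meet the demand, the formula is unsatisfiable by Lemma~\ref{lem:yes}. Otherwise run the algorithm. For a satisfiable formula, its output has $V(H)\le\gamma^2(5h+1)$ by Lemma~\ref{lem:yes}. For an unsatisfiable formula, $V(H)\ge2^h$ by Lemma~\ref{lem:no}. By \eqref{eq:gap}, the two cases can be told apart.
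\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AAZ} M.~Andrews, S.~Antonakopoulos, and L.~Zhang. Minimum-cost network design with (dis)economies of scale. \emph{SIAM J. Comput.} 45, 2016.
\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM} 45, 1998.
\bibitem{AR} Y.~Aumann and Y.~Rabani. An $O(\log k)$ approximate min-cut max-flow theorem and approximation algorithm. \emph{SIAM J. Comput.} 27, 1998.
\bibitem{AAG} B.~Awerbuch, Y.~Azar, E.~Grove, M.-Y.~Kao, P.~Krishnan, and J.~Vitter. Load balancing in the $L_p$ norm. \emph{FOCS}, 1995.
\bibitem{BMV} V.~Bonifaci, K.~Mehlhorn, and G.~Varma. Physarum can compute shortest paths. \emph{J. Theor. Biol.} 309, 2012. arXiv:1106.0423.
\bibitem{CCKK} D.~Chakrabarty, C.~Chekuri, S.~Khanna, and N.~Korula. Approximability of capacitated network design. \emph{Algorithmica} 72, 2015.
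\bibitem{CKLN} D.~Chakrabarty, R.~Krishnaswamy, S.~Li, and S.~Narayanan. Capacitated network design on undirected graphs. \emph{APPROX}, 2013.
\bibitem{CLSWZ} P.~H.~Chan, L.~C.~Lau, A.~Schild, S.~C.~Wong, and H.~Zhou. Network design for $s$-$t$ effective resistance. \emph{ACM Trans. Algorithms} 18, 2022.
\bibitem{CCC} M.~Charikar, C.~Chekuri, T.~Cheung, Z.~Dai, A.~Goel, S.~Guha, and M.~Li. Approximation algorithms for directed Steiner problems. \emph{J. Algorithms} 33, 1999.
\bibitem{EKS} G.~Even, G.~Kortsarz, and W.~Slany. On network design problems: fixed cost flows and the covering Steiner problem. \emph{ACM Trans. Algorithms} 1, 2005.
\bibitem{Feige} U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM} 45, 1998.
\bibitem{HK} E.~Halperin and R.~Krauthgamer. Polylogarithmic inapproximability. \emph{STOC}, 2003.
\bibitem{Hassin} R.~Hassin. Approximation schemes for the restricted shortest path problem. \emph{Math. Oper. Res.} 17, 1992.
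\bibitem{Karger} D.~Karger. Random sampling in cut, flow, and network design problems. \emph{Math. Oper. Res.} 24, 1999.
\bibitem{KMR} D.~Karger, R.~Motwani, and G.~Ramkumar. On approximating the longest path in a graph. \emph{Algorithmica} 18, 1997.
\bibitem{KR} D.~Klein and M.~Randi\'c. Resistance distance. \emph{J. Math. Chem.} 12, 1993.
\bibitem{LZ} L.~C.~Lau and H.~Zhou. A spectral approach to network design. \emph{SIAM J. Comput.} 51, 2022.
\bibitem{LLR} N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. \emph{Combinatorica} 15, 1995.
\bibitem{LR} D.~Lorenz and D.~Raz. A simple efficient approximation scheme for the restricted shortest path problem. \emph{Oper. Res. Lett.} 28, 2001.
\bibitem{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.} 27, 1998.
\end{thebibliography}

\end{document}
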